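\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Spacelike blow-up is of ODE type]{Sawtooth regions and the semilinear wave equation: spacelike blow-up is of ODE type almost everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be any solution of $\Box u=|u|^{p-1}u$ with locally finite energy data in $\rn$, $n\ge2$, and let $t=T(x)$ be its blow-up surface. We show that at almost every point where $|\nabla T|<1$, $u$ is asymptotic to a Lorentz transform of the space-independent solution. For $n\le 6$ this holds for every power up to and including the energy-critical one. For subcritical powers, these points form an open set on which $T$ is $C^{1,\alpha}$.
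\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper concerns a free boundary of hyperbolic type: the surface on which a solution of
\begin{equation}\label{nlw}
\Box u:=\partial_t^2u-\Delta u=|u|^{p-1}u,\qquad x\in\rn,\quad n\ge2,
\end{equation}
ceases to exist. We prove that, almost everywhere on the spacelike part of this surface, $u$ blows up like a solution of the ODE $u''=|u|^{p-1}u$. The data are arbitrary in $H^1_\loc\times L^2_\loc$. No smallness, sign, symmetry or monotonicity is assumed.

Throughout, $p$ is finite and $1<p\le p_n$, where
\[
p_2:=\infty,\qquad p_n:=\frac{n+2}{n-2}\quad(3\le n\le6),\qquad p_n:=\frac{n}{n-3}\quad(n\ge7).
\]
The maximal solution is then defined in a region $\D=\{0\le t<T(x)\}$ (see Section \ref{s2}). Either $T\equiv\infty$, or $T$ is finite and $1$-Lipschitz, and we always assume the latter. Set
\[
a:=\frac2{p-1},\qquad \kappa:=\big(a(a+1)\big)^{1/(p-1)}.
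\]
Each affine function $L$ on $\rn$ with $|\nabla L|<1$ gives a \emph{half-space solution}
\[
\Phi_L(x,t):=\kappa\,(1-|\nabla L|^2)^{a/2}\,\big(L(x)-t\big)^{-a},\qquad t<L(x).
\]
These are the Lorentz transforms and translates of $\Phi_0=\kappa(-t)^{-a}$. When $L(x)=d\cdot x$, we write $\Phi_d$.

\begin{definition}\label{defode} ({\bf ODE point}). We call $x_0$ an ODE point if $T$ is differentiable at $x_0$, the vector $d=\nabla T(x_0)$ satisfies $|d|<1$, and, for one choice of sign,
\[
u_r(x,t):=r^a\,u\big(x_0+rx,\,T(x_0)+rt\big)\longrightarrow\pm\Phi_d\quad\text{in } H^1_\loc(\{t<d\cdot x\}),\quad\text{as } r\to0.
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{t1}
Let $n\ge2$ and $1<p\le p_n$. For almost every $x_0\in\rn$, either $|\nabla T(x_0)|=1$, or $x_0$ is an ODE point.
\end{theorem}

Recall that $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\lambda|x-x_0|$ near $x_0$, for some $\lambda<1$. In the customary similarity variables, the theorem has this consequence.

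\begin{corollary}\label{c1}
For almost every non-characteristic point $x_0$, with $d=\nabla T(x_0)$, the function $w(y,s):=e^{-as}u(x_0+e^{-s}y,T(x_0)-e^{-s})$ satisfies
\[
(w,\partial_sw)\longrightarrow\pm\Big(\kappa\,\frac{(1-|d|^2)^{a/2}}{(1+d\cdot y)^{a}},\,0\Big)\quad\text{in } H^1\times L^2(\{|y|<1\}),\quad\text{as }s\to\infty.
\]
\end{corollary}

\noindent{\it Remark}. Neither exception can simply be dropped. For $n=p=3$, the vertex of a non-constant self-similar solution from \cite{BBMW} is non-characteristic but is not an ODE point. For $n=3$, $p=5$, the type II solutions of \cite{KST} agree with a regular solution outside a backward light cone (see \cite{DKM}). Hence $T(x)=T(0)+|x|$ near their singular point. We prove nothing about the set where $|\nabla T|=1$.

Below the energy-critical power, we obtain a partial regularity theorem.

\begin{theorem}\label{t2}
Suppose in addition that $\frac{p+1}{p-1}>\frac n2$, i.e., that $p$ is energy-subcritical. Then the ODE points form an open set, which coincides with $\{|\nabla T|<1\}$ up to a null set. On this open set, $T\in C^{1,\alpha}_\loc$ for every $0<\alpha<\min\{1,\frac{p+1}{p-1}-\frac n2\}$.
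\end{theorem}

We now turn to earlier work. Caffarelli and Friedman \cite{CF} proved that the blow-up surface is $C^1$, with ODE behavior, for $n\le 3$ and data satisfying sign and monotonicity conditions. In dimension one, Merle and Zaag \cite{MZ2,MZ3,MZ4} gave a complete description for general data, and they extended it to radial solutions away from the origin \cite{MZ5}. For non-radial solutions with $n\ge2$, and $p$ at most the conformal power $\frac{n+3}{n-1}$, they determined the blow-up \emph{rate} at non-characteristic points \cite{MZ1}. Above the conformal power, weaker upper bounds were obtained in \cite{KSV,HZ}. Solutions with ODE behavior on a prescribed spacelike surface were constructed in \cite{KL,CMZ}, and the stability of $\Phi_0$ has been studied in \cite{DSc,Don}, among others.

The closest results to ours are those of \cite{MZ6,MZ7}. For subconformal $p$, they show that the non-characteristic points with an ODE profile form an open set, on which $T$ is $C^1$. They do not decide whether a given solution has any such point. The obstacle is that the one-dimensional proof classifies all self-similar profiles, and no such classification is available when $n\ge2$. To our knowledge, it has been open whether a general solution has the ODE profile anywhere, even if its blow-up surface is assumed to be uniformly spacelike. Theorem \ref{t1} answers this without classifying profiles, and it also covers superconformal powers.

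Our method has a parallel in the theory of harmonic measure. Hofmann and Martell \cite{HM}, extending an argument of Lewis and Vogel \cite{LV}, work in a sawtooth region that touches the boundary on a large set (see also \cite{HLMN}, and \cite{BHMN} for the heat equation). Integrating by parts over the whole sawtooth, they bound $\iint G\,|\nabla^2G|^2$ for the Green function $G$. The cubes at which $\nabla G$ oscillates therefore satisfy a packing condition, and at the remaining cubes $G$ is close to a half-space solution. We borrow the use of a square function on a sawtooth for \eqref{nlw}. The role of $\nabla G$ is played by $U=\rho^au$, where $\rho$ is a smoothed Lorentzian distance to the boundary of a sawtooth, and the square function is $\iint\rho\,|DU|^2$. (Similar ratios for Green functions appear in \cite{DLM}.)

Two points require a different treatment. First, in \cite{HM} a stopping time and the maximum principle give pointwise bounds before one integrates by parts. We have no such bounds. Instead we use a virial inequality, in the spirit of Levine \cite{Le}, which makes the estimate close by itself. Second, the sawtooth is merely Lipschitz, so all errors must be quadratic in its $\beta$-numbers. This is achieved by the normalization of $\rho$ and by the choice of $\partial_tU$ as multiplier. The resulting energy is a relative of the Antonini--Merle functional \cite{AM}. That functional is attached to a single light cone, and is monotone only up to the conformal power. Integrating over a sawtooth removes this restriction, at the price of a null set.

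Theorem \ref{t2} follows at once from Theorem \ref{t1} and the next result. For subconformal $p$, its $C^1$ version is due to \cite{MZ6,MZ7}. We prove it by the familiar method of improvement of flatness, as in \cite{Sa}.

\begin{proposition}\label{pflat}
Let $p$ and $\alpha$ be as in Theorem \ref{t2}. Every ODE point has a neighborhood that consists of ODE points, and in which $T$ is $C^{1,\alpha}$.
\end{proposition}

Section \ref{s2} collects definitions and standard facts. We construct the sawtooth regions in Section \ref{s3}, and prove Theorem \ref{t1} in Section \ref{s4}. Proposition \ref{pflat} is proved in Section \ref{s5}, and Corollary \ref{c1} in Section \ref{s6}.

\section{Preliminaries}\label{s2}

We write $f(u):=|u|^{p-1}u$, $D:=(\nabla,\partial_t)$, $B_R:=B(0,R)\subset\rn$, and
\[
\langle Dv,Dw\rangle:=v_tw_t-\nabla v\cdot\nabla w,\qquad v[t]:=(v,v_t)(\cdot,t),\qquad \HH(B):=H^1(B)\times L^2(B).
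\]
The norm $|Dv|$ is the Euclidean one. Equation \eqref{nlw} is invariant under translations, Lorentz transformations, the change $u\mapsto-u$, and the scaling $u\mapsto r^au(r\,\cdot)$.

If $v$ is defined in $\rn\times[s,s']$ and vanishes for $|x|>R$, then
\begin{equation}\label{str}
\sup_t\|v[t]\|_{\HH(\rn)}+\|v\|_{L^p_tL^{2p}_x}\le C\big(\|v[s]\|_{\HH(\rn)}+\|\Box v\|_{L^1_tL^2_x}\big),
\end{equation}
where $C$ depends on $n,p,R$ and $s'-s$. For $n=2$ this follows from the energy and Sobolev inequalities. Otherwise it follows from H\"older's inequality and the Strichartz estimate \cite{KT}, with exponents $(p_n,2p_n)$ if $3\le n\le6$, and $(2,2p_n)$ if $n\ge7$.

\begin{definition} ({\bf Solution}). A solution in an open set is a distributional solution of \eqref{nlw} such that $\phi u\in C_tH^1\cap C^1_tL^2\cap L^p_tL^{2p}_x$ for every test function $\phi$ supported in that set.
\end{definition}

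\begin{lemma}
The class of solutions is Lorentz invariant.
\end{lemma}

\begin{proof}
Let $v=\phi u$, so that $g:=\Box v\in L^1_tL^2_x$. By Duhamel's formula, $v$ is the integral over $s$ of the free waves with data $(0,g(\cdot,s))$ at time $s$, each cut off to $t>s$. A Lorentz transform of a free wave is a free wave of comparable energy. By Minkowski's inequality, the left side of \eqref{str}, computed in the new frame, is therefore at most $C\|g\|_{L^1_tL^2_x}$. Continuity in the new time variable follows by mollifying $v$.
\end{proof}

A \emph{truncated cone} with base $B(y,R)\times\{s\}$ is a set
\[
K=\{s\le t<s',\ |x-y|<R-(t-s)\},\qquad s'\le s+R.
\]
By \eqref{str}, solutions are unique in truncated cones, and the Cauchy problem is solvable in small ones. The set $\D$ is the union of all cones based on $\{t=0\}$ in which it is solvable (see \cite{Al,MZ1}). Equivalently, $\D$ is the largest relatively open subset of $\{t\ge0\}$ that carries a solution with the given data and contains the causal past, down to $t=0$, of each of its points.

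Let $\Ss$ be the graph of $T$. In every Lorentz frame, $\Ss$ is the graph of a $1$-Lipschitz function, which we again call $T$. Near $\Ss$, the set $\D$ is the region below this graph. The notions of ODE point, of spacelike tangent plane, and of null subset of $\Ss$ do not depend on the frame. The next lemma holds in every frame.

\begin{lemma}[Stability]\label{lstab}
Let $K$ be a truncated cone whose base $B(y,R)\times\{s\}$ has closure in $\D$. Let $\Phi$ be a solution that is smooth on $\overline K$. There are $\eps_0$ and $C$, depending only on $n,p,R$ and $\sup_K|\Phi|$, with the following property. If $\|(u-\Phi)[s]\|_{\HH(B(y,R))}\le\eps\le\eps_0$, then $K\subset\D$. Moreover, $u-\Phi$ agrees in $K$ with a function for which the left side of \eqref{str} is at most $C\eps$.
\end{lemma}

\begin{proof}
Let $q:=\min\{p,2\}$ and $\mathcal N(v):=f(\Phi+v)-f(\Phi)-f'(\Phi)v$. Then $\mathcal N(0)=0$, and
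\begin{equation}\label{nonl}
|\mathcal N(v)-\mathcal N(w)|\le C\big(m^{q-1}+m^{p-1}\big)|v-w|,\qquad m:=|v|+|w|.
\end{equation}
Extend the data of $u-\Phi$ to $\rn$, with compact support and norm at most $C\eps$, and consider
\[
\Box v-1_Kf'(\Phi)v=1_K\,\mathcal N(v).
\]
By Gronwall's inequality, \eqref{str} remains true with the bounded potential $1_Kf'(\Phi)$. By \eqref{nonl}, the contraction principle then gives a solution of norm at most $C\eps$. The function $\Phi+v$ solves \eqref{nlw} in $K$, and agrees with $u$ in $K\cap\D$ by uniqueness. The set $K\cup\D$ contains the past of each of its points, so $K\subset\D$ by maximality.
\end{proof}

We also use Dorronsoro's theorem \cite{Do}; see \cite{DS} for this form of it. If $\psi$ is Lipschitz on $\rn$, then
\begin{equation}\label{dor}
\int_{B_R}\int_0^R\beta(x,r)^2\,\frac{dr}r\,dx\le C\,\|\nabla\psi\|_\infty^2R^n,
\end{equation}
where $\beta(x,r)^2:=\inf_L r^{-n-2}\int_{B(x,r)}|\psi-L|^2$, the infimum being over affine functions $L$.

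\section{Proof of Theorem \ref{t1}, step 1: the sawtooth regions}\label{s3}

Let $\eta>0$ be a small constant, depending only on $n$ and $p$, to be fixed below. In Sections \ref{s3} and \ref{s4}, implicit constants and constants $C$ depend only on $n$ and $p$. Constants that may also depend on $u$, on $\eta$, and on the set $F$ below are denoted by $C_*$.

Suppose that $\Ss$ has a spacelike tangent plane at some point. In a frame with rational velocity, this plane has slope less than $\eta/4$. Hence, for some integer $j$, the spatial coordinate $y$ of the point satisfies
\begin{equation}\label{cone}
T(x)\ge T(y)-\tfrac\eta2|x-y|
\end{equation}
whenever $|x-y|\le1/j$. There are countably many frames and integers $j$, and each pair defines a closed set of points $y$. By Rademacher's theorem, it suffices to show that almost every point of each such set is an ODE point.

This is a local statement. After translating and rescaling, we may therefore assume the following, with $R_0:=10/\eta$.
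\begin{itemize}
\item $F\subset\overline{B_1}$ is compact, $0\in F$, and $T(0)=0$.
\item \eqref{cone} holds for $y\in F$ and $|x-y|\le R_0$.
\item $\D$ contains $\{|x|<R_0,\ -R_0<t<T(x)\}$.
\end{itemize}
We must show that almost every point of $F$ is an ODE point.

Define the sawtooth region over $F$ by
\[
\psi(x):=\max_{y\in F}\big(T(y)-\eta|x-y|\big),\qquad\Omega:=\{t<\psi(x)\},\qquad\Omega_0:=\Omega\cap\{t\ge-3\},
\]
and put $\delta(x,t):=\psi(x)-t$. The function $\psi$ is $\eta$-Lipschitz. By \eqref{cone}, $|T|\le\eta/2$ on $F$, so $\psi(x)\le2\eta-\eta|x|$. Also by \eqref{cone}, $\psi=T$ on $F$, and $\psi<T$ on $B_{R_0-1}\setminus F$. Consequently $\Omega_0$ is a bounded subset of $\D$, and
\begin{equation}\label{base}
\overline\Omega\cap\{-3\le t\le-2\}\ \text{ is a compact subset of }\D.
\end{equation}

Let $\W$ be a family of dyadic Whitney cubes of $\Omega$, with side lengths $\ell(I)$. We choose it so that the doubles $2I$ lie in $\Omega$ and have bounded overlap, and so that $\delta\approx\ell(I)$ on $2I$. We write $x_I$ for the spatial coordinate of the center of $I$.

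\begin{lemma}\label{lrho}
There are a smooth function $\rho$ on $\Omega$, and numbers $0\le\gamma_I\lesssim\eta$, such that:
\begin{enumerate}
\item[(a)] $|\rho/\delta-1|+|\rho_t+1|+|\nabla\rho|\lesssim\eta$.
\item[(b)] $|\langle D\rho,D\rho\rangle-1|+\rho\,|D^2\rho|\lesssim\gamma_I$ on $I$.
\item[(c)] $\sum_{I\cap\Omega_0\ne\emptyset}\gamma_I^2\,\ell(I)^n\le C_*$.
\item[(d)] If $\psi$ is differentiable at $x_0$, $d=\nabla\psi(x_0)$, and $P=(x_0,\psi(x_0))$, then as $r\to0$,
\[
r^{-1}\rho(P+r\,\cdot)\to\rho_d:=\frac{d\cdot x-t}{\sqrt{1-|d|^2}}\quad\text{in }C^1_\loc(\{t<d\cdot x\}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_I$ be the best affine approximation of $\psi$ in $L^2(B_I)$, where $B_I:=B(x_I,2\sqrt n\,\ell(I))$. Let $\beta_I:=\beta(x_I,2\sqrt n\,\ell(I))$. Then $\beta_I+|\nabla L_I|\lesssim\eta$, and $|L_I-\psi|\lesssim\eta\,\ell(I)$ on $B_I$. Take a Whitney partition of unity $\{\varphi_I\}$ subordinate to $\{2I\}$, and set
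\[
\rho_I:=\frac{L_I(x)-t}{\sqrt{1-|\nabla L_I|^2}},\qquad\rho:=\sum_I\varphi_I\rho_I,\qquad\gamma_I:=\sum_{J:\,2J\cap2I\ne\emptyset}\beta_J.
\]
If $2I$ meets $2J$, then $B_I\cap B_J$ contains a ball of radius comparable to $\ell(I)$. Hence
\[
\ell(I)^{-1}|L_I-L_J|+|\nabla L_I-\nabla L_J|\lesssim\beta_I+\beta_J\quad\text{on }B_I.
\]
Writing $\rho-\rho_I=\sum_J\varphi_J(\rho_J-\rho_I)$, we obtain
\[
|D^j(\rho-\rho_I)|\lesssim\gamma_I\,\ell(I)^{1-j}\quad\text{on }I,\qquad j=0,1,2.
\]
This gives (a). It also gives (b), because $\rho_I$ is affine and $\langle D\rho_I,D\rho_I\rangle=1$.

The projections to $\rn$ of the Whitney cubes of a given size have bounded overlap. Moreover, $\beta_I\lesssim\beta(x,r)$ for $x$ in the projection of $I$ and $4\sqrt n\le r/\ell(I)\le8\sqrt n$. Thus (c) follows from \eqref{dor}.

Finally, consider cubes with $|x_I-x_0|\le M\ell(I)$ and $\ell(I)\to0$, for a fixed $M$. On $B_I$, both $\psi$ and $L_I$ are within $o(\ell(I))$ of the tangent plane of $\psi$ at $x_0$. Hence $\nabla L_I\to d$ and $\gamma_I\to0$, which gives (d).
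\end{proof}

We now set $U:=\rho^au$ in $\Omega\cap\D$. Since $ap=a+2$, equation \eqref{nlw} becomes
\begin{equation}\label{eqU}
\rho^2\,\Box U-2a\rho\,\langle D\rho,DU\rangle+V'(U)=\mathcal E\,U,
\end{equation}
where
\[
V(U):=\frac{a(a+1)}2U^2-\frac{|U|^{p+1}}{p+1},\qquad\mathcal E:=a\rho\,\Box\rho-a(a+1)\big(\langle D\rho,D\rho\rangle-1\big).
\]
By Lemma \ref{lrho}(b), $|\mathcal E|\lesssim\gamma_I$ on $I$.

The next lemma is our substitute for pointwise bounds. Put $\lambda:=2/(p+1)<1$. We call a weight $\omega\in C^2_c(\Omega\cap\D)$ \emph{admissible}, with constant $A$, if
\[
0\le\omega\le A,\qquad\rho\,|D\omega|+\rho^2|D^2\omega|\le A\,\omega^\lambda.
\]
Products of functions that satisfy these bounds satisfy them again, with a larger constant.

\begin{lemma}\label{lvir}
If $\omega$ is admissible, then
\[
\iint\omega\,\frac{|U|^{p+1}}\rho\le\frac{p+3}4\iint\omega\,\rho\,|DU|^2+C_A\iint_{\operatorname{supp}\omega}\frac1\rho,
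\]
where $C_A$ depends only on $n$, $p$ and $A$.
\end{lemma}

\begin{proof}
Let $\varpi:=\omega\rho^{2a+1}$. Testing \eqref{nlw} against $u\varpi$ gives
\[
\iint|u|^{p+1}\varpi=\iint\big(|\nabla u|^2-u_t^2\big)\varpi+\frac12\iint u^2\,\Box\varpi.
\]
Since $a(p+1)=2a+2$, the left side equals $\iint\omega|U|^{p+1}/\rho$. On the right, we discard $-u_t^2$ and use
\[
|\nabla u|\le\rho^{-a}\big(|\nabla U|+C|U|/\rho\big),\qquad|\Box\varpi|\le C_A\,\rho^{2a-1}\omega^\lambda.
\]
For any $\sigma>0$, the right side is then at most
\[
(1+\sigma)\iint\omega\rho\,|DU|^2+C_{A,\sigma}\iint\omega^\lambda\,\frac{U^2}\rho.
\]
Now $\omega^\lambda U^2=(\omega|U|^{p+1})^\lambda$. By Young's inequality, the last term is at most $\sigma$ times the left side, plus $C_{A,\sigma}\iint_{\operatorname{supp}\omega}\rho^{-1}$. Choose $\sigma$ so that $\frac{1+\sigma}{1-\sigma}=\frac{p+3}4$.
\end{proof}

Fix an integer $k\ge3$ with $k-2\ge\lambda k$. For each $I\in\W$, let $\phi_I$ be the $k$-th power of a standard bump function that equals $1$ on $I$ and is supported in $2I$. These functions satisfy the admissibility bounds with a uniform constant.

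\section{Proof of Theorem \ref{t1}, step 2: packing and half-space approximation}\label{s4}

The following estimate is the counterpart of the Lewis--Vogel square function bound in \cite{HM}.

\begin{lemma}\label{lsq}
If $\eta$ is small enough, depending only on $n$ and $p$, then
\[
\iint_{\Omega\cap\{t>-2\}}\rho\,|DU|^2\,dx\,dt<\infty.
\]
\end{lemma}

\begin{proof}
Let $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$, with $h'(s)=c\,(s-1)^k(2-s)^k$ on $[1,2]$. By the choice of $k$,
\[
|h'|+|h''|\lesssim h^\lambda,\qquad|h''|+|h'''|\lesssim(h')^\lambda.
\]
Let $\zeta(t):=h(t+4)$, and for small $\eps>0$ set
\[
\omega:=\zeta\,h(\rho/\eps),\qquad\widetilde\omega:=\zeta\,(\rho/\eps)\,h'(\rho/\eps).
\]
These weights are supported in $\Omega_0$, where $\rho\lesssim1$. Hence $\omega$, $\widetilde\omega$ and $\omega\phi_I$ are admissible, uniformly in $\eps$ and $I$. Note that
\[
\omega_t=\zeta'\,h(\rho/\eps)+\widetilde\omega\,\rho_t/\rho,\qquad\nabla\omega=\widetilde\omega\,\nabla\rho/\rho.
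\]

We multiply \eqref{eqU} by $\omega U_t$ and integrate, using
\[
U_t\,\Box U=\partial_t\big(\tfrac12|DU|^2\big)-\operatorname{div}(U_t\nabla U),\qquad V'(U)U_t=\partial_tV(U).
\]
Both identities are justified by mollification, since locally $DU\in L^\infty_tL^2_x$ and $\Box U,f(U)\in L^1_tL^2_x$. With $e:=\frac12\rho^2|DU|^2+V(U)$, the result is
\begin{equation}\label{ident}
\mathcal I+\mathcal{II}=\mathcal{III}+\mathcal{IV},
\end{equation}
where
\begin{align*}
\mathcal I&:=\iint\omega\rho\,\Big(-\rho_t|DU|^2-2a\rho_tU_t^2+(2+2a)\,U_t\,\nabla\rho\cdot\nabla U\Big),\\
\mathcal{II}&:=\iint\frac{\widetilde\omega}\rho\,\Big(-\rho_t\,e+\rho^2\,U_t\,\nabla\rho\cdot\nabla U\Big),\\
\mathcal{III}&:=\iint\zeta'\,h(\rho/\eps)\,e,\qquad\qquad\mathcal{IV}:=\iint\omega\,\mathcal E\,UU_t.
\end{align*}
Let $J:=\iint\omega\rho\,|DU|^2$, which is finite. We estimate the four terms in turn.

By Lemma \ref{lrho}(a), $\mathcal I\ge J/2$ when $\eta$ is small.

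By Lemma \ref{lrho}(a) again,
\[
\mathcal{II}\ge\Big(\frac12-C\eta\Big)\iint\widetilde\omega\,\rho\,|DU|^2-\frac{1+C\eta}{p+1}\iint\widetilde\omega\,\frac{|U|^{p+1}}\rho.
\]
Since $\frac{p+3}{4(p+1)}<\frac12$, Lemma \ref{lvir} shows that for small $\eta$,
\[
\mathcal{II}\ge-C\iint_{\Omega_0\cap\{\eps\le\rho\le2\eps\}}\rho^{-1}\ge-C_*.
\]

In $\mathcal{III}$ we have $\zeta'\ge0$ and $e\lesssim\rho^{2a+2}|Du|^2+\rho^{2a}u^2$. By \eqref{base}, $\mathcal{III}\le C_*$.

Finally, $\mathcal{IV}\le J/4+\iint\omega\,\mathcal E^2U^2/\rho$. We use $U^2\le1+|U|^{p+1}$, and apply Lemma \ref{lvir} to each weight $\omega\phi_I$. This gives
\begin{align*}
\iint\omega\,\mathcal E^2\,\frac{U^2}\rho
&\lesssim\sum_{I\cap\Omega_0\ne\emptyset}\gamma_I^2\iint\omega\phi_I\,\frac{1+|U|^{p+1}}\rho\\
&\lesssim\sum_{I\cap\Omega_0\ne\emptyset}\gamma_I^2\Big(\ell(I)^n+\iint_{2I}\omega\rho\,|DU|^2\Big)\le C_*+C\eta^2J.
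\end{align*}
In the last step we used Lemma \ref{lrho}(c), the bound $\gamma_I\lesssim\eta$, and the bounded overlap of the cubes $2I$.

Thus \eqref{ident} yields $J/2\le C_*+(1/4+C\eta^2)J$. For small $\eta$ we conclude that $J\le C_*$, uniformly in $\eps$. Now let $\eps\to0$.
\end{proof}

We fix $\eta<1/3$ as in the lemma. Given $\eps>0$, call a cube $I\in\W$ with $I\subset\{t>-2\}$ \emph{$\eps$-bad} if
\[
\iint_I\rho\,|DU|^2>\eps\,\ell(I)^n.
\]
By Lemma \ref{lsq}, these cubes satisfy the packing condition
\[
\sum_{I\ \eps\text{-bad}}\ell(I)^n\le C_*/\eps.
\]
By the Borel--Cantelli lemma, almost every $x_0\in F$ therefore has the following property.
\begin{equation}\label{good}
\text{For all }\eps,M>0,\text{ only finitely many $\eps$-bad cubes satisfy }|x_I-x_0|\le M\ell(I).
\end{equation}
Fix such a point at which both $T$ and $\psi$ are differentiable. Since $\psi\le T$ nearby, with equality at $x_0$, the two functions have the same gradient $d$ there, and $|d|\le\eta$. Let $P:=(x_0,T(x_0))$, $H:=\{t<d\cdot x\}$, and $U_r:=U(P+r\,\cdot)$.

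\begin{lemma}\label{lhalf}
As $r\to0$, $u_r$ converges in $H^1_\loc(H)$ to one of the functions $0$, $\Phi_d$, $-\Phi_d$.
\end{lemma}

\begin{proof}
Let $K\subset H$ be compact. For small $r$, the set $P+rK$ is covered by boundedly many Whitney cubes with $\ell(I)\approx r$ and $|x_I-x_0|\lesssim r$, with constants depending on $K$. The same holds for the doubles of these cubes. By \eqref{good} and scaling, $DU_r\to0$ in $L^2_\loc(H)$. By Lemma \ref{lvir} with the weights $\phi_I$, the functions $U_r$ are bounded in $L^{p+1}_\loc(H)$.

By Poincar\'e's inequality, every sequence $r\to0$ thus has a subsequence along which $U_r$ tends to a constant $c$ in $H^1_\loc(H)$. By Lemma \ref{lrho}(d), $u_r\to c\,\rho_d^{-a}$ in $H^1_\loc(H)$ along this subsequence. The $L^{p+1}$ bound gives convergence of $f(u_r)$ in $L^1_\loc(H)$. Hence $c\,\rho_d^{-a}$ solves \eqref{nlw}, which means that $a(a+1)c=f(c)$. So $c\in\{0,\kappa,-\kappa\}$.

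The average of $U_r$ over a fixed ball in $H$ is continuous in $r$, and its limit points lie in this finite set. It therefore converges, and $c$ does not depend on the subsequence. Since $\kappa\rho_d^{-a}=\Phi_d$, the lemma follows.
\end{proof}

It remains to exclude the limit $0$. Since $|d|<1/3$, the cylinder $\overline{B_3}\times[-2,-1]$ lies in $H$. If $u_r\to0$, then by Fubini's theorem there are $r>0$ and $s\in[-2,-1]$ for which $\|u_r[s]\|_{\HH(B_3)}$ is as small as we please. Apply Lemma \ref{lstab} to $u_r$, with $\Phi=0$ and the full cone over $B_3\times\{s\}$. This cone contains the origin, so $P\in\D$, a contradiction.

Thus $x_0$ is an ODE point, and Theorem \ref{t1} is proved.\qed

\section{Flatness implies regularity: proof of Proposition \ref{pflat}}\label{s5}

Set $b:=a+1=\frac{p+1}{p-1}$, so that $b>n/2$, and fix $\alpha<\alpha'<\min\{1,b-n/2\}$. Constants may now depend on $\alpha$ and $\alpha'$. We use the scale invariant norms
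\[
N_R(g;y,r,t):=r^{a-n/2}\Big(\|g(\cdot,t)\|_{L^2(B(y,Rr))}+r\,\|Dg(\cdot,t)\|_{L^2(B(y,Rr))}\Big).
\]
For an affine function $L$ of small slope, and $R\in\{2,3\}$, define the \emph{excess}
\[
E_R(y,r,L):=N_R\big(u-\Phi_L;\,y,r,L(y)-r\big).
\]
We take it to be infinite unless the closed disc on which it is measured lies in $\D$.

Since $f'(\Phi_0)=b(b+1)t^{-2}$, the next lemma concerns the linearization of \eqref{nlw} at $\Phi_0$.

\begin{lemma}\label{llin}
Let $w$ solve $\Box w=b(b+1)t^{-2}w$ in $\rn\times[-1,0)$, with $\|w[-1]\|_{\HH(\rn)}\le1$. For each $\theta\in(0,1/10)$ there is an affine function $A(x)$, with $|A(0)|+|\nabla A|\le C$, such that
\[
N_3\big(w-|t|^{-b}A;\,0,\theta,t\big)\le C\theta^{\alpha'},\qquad\theta/2\le-t\le2\theta.
\]
The constant $C$ is independent of $\theta$.
\end{lemma}

\begin{proof}
Let $s:=-t$ and $\phi:=s^bw$. We take Fourier transforms in $x$, and write $'$ for $\partial_s$. Let $\mu:=\max\{1,|\xi|\}$, and let $g(\xi)$ be the value of $\mu|\hat w|+|\hat w'|$ at $s=1$. Then $\|g\|_{L^2}\le C$.

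For $1/\mu\le s\le1$, we use $\hat w''+|\xi|^2\hat w=b(b+1)s^{-2}\hat w$. Since $\int_{1/\mu}^1(\mu s^2)^{-1}ds\le1$, Gronwall's inequality gives $\mu|\hat w|+|\hat w'|\le Cg$. Hence
\begin{equation}\label{high}
\mu|\hat\phi|+|\hat\phi'|\le Cs^bg,\qquad1/\mu\le s\le1.
\end{equation}
For $s\le1/\mu$, we use $\hat\phi''-\frac{2b}s\hat\phi'+|\xi|^2\hat\phi=0$. The quantity $|\hat\phi'|^2+|\xi|^2|\hat\phi|^2$ is nondecreasing in $s$, so $|\hat\phi'|\le C\mu^{-b}g$ by \eqref{high}. Integration in $s$ then bounds $\hat\phi$. We insert this bound in $(s^{-2b}\hat\phi')'=-s^{-2b}|\xi|^2\hat\phi$, and use $b>1$, to obtain
\begin{equation}\label{low}
|\hat\phi|\le C\mu^{-b-1}g,\qquad|\hat\phi'|\le C(s\mu)\,\mu^{-b}g,\qquad s\le1/\mu.
\end{equation}

Write $\phi=\phi_1+\phi_2$, where $\hat\phi_1$ is the part with $|\xi|\le1/(2\theta)$. Let $\theta/2\le s\le2\theta$. By \eqref{high} and \eqref{low},
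\[
\|\phi_2\|_{L^2(\rn)}+\theta\,\|D\phi_2\|_{L^2(\rn)}\le C\theta^{b+1}.
\]
So $s^{-b}\phi_2$ contributes at most $C\theta^{b-n/2}\le C\theta^{\alpha'}$ to $N_3$.

Since $b-\alpha'>n/2$, the Cauchy--Schwarz inequality gives $\int\mu^{\alpha'-b}g\,d\xi\le C$. As $s\mu\le1$ on the support of $\hat\phi_1$, \eqref{low} shows that
\[
\|\phi_1(\cdot,s)\|_{C^{1,\alpha'}(\rn)}\le C,\qquad|\partial_s\phi_1|+\theta\,|\partial_s\nabla\phi_1|\le C\theta^{\alpha'}.
\]
Let $A$ be the first order Taylor polynomial of $\phi_1(\cdot,\theta)$ at $0$. Then
\[
|\phi_1-A|+\theta\,|D(\phi_1-A)|\le C\theta^{1+\alpha'}\quad\text{for }|x|\le3\theta.
\]
Thus $s^{-b}(\phi_1-A)$ contributes at most $C\theta^{a-b+1+\alpha'}=C\theta^{\alpha'}$.
\end{proof}

\begin{lemma}\label{limp}
There are $\theta\in(0,1/10)$, $\eps_1>0$ and $C$ with the following property. If $|\nabla L|\le\eps_1$ and $E_2(y,r,L)\le\eps\le\eps_1$, then there is an affine function $L'$ such that
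\[
E_3(y,\theta r,L')\le\theta^\alpha\eps,\qquad r^{-1}|L'(y)-L(y)|+|\nabla L'-\nabla L|\le C\eps.
\]
Moreover,
\begin{equation}\label{inter}
N_1(u-\Phi_L;y,r,t)\le C\eps,\qquad L(y)-r\le t<L(y)-\theta r/4.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $y=0$, $L(0)=0$ and $r=1$. We shall choose $\theta$ first, and then $\eps_1\le\theta/16$. Let
\[
K:=\{-1\le t<-\theta/4,\ |x|<1-t\}.
\]
On $K$ we have $L(x)-t\ge\theta/8$. By Lemma \ref{lstab}, if $\eps_1$ is small, then $K\subset\D$, and $v:=u-\Phi_L$ has norm at most $C_\theta\eps$ there. This gives \eqref{inter}.

Extend $v[-1]$ from $B_2$ to $\rn$, with norm at most $C\eps$. Let $w$ solve the linear equation of Lemma \ref{llin} with these data. With $\mathcal N$ and $q$ as in Lemma \ref{lstab}, we have in $K$
\[
\big(\Box-f'(\Phi_0)\big)(v-w)=\big(f'(\Phi_L)-f'(\Phi_0)\big)v+\mathcal N(v).
\]
By \eqref{nonl}, the right side has norm at most $C_\theta\,\eps_1^{q-1}\eps$ in $L^1_tL^2_x(K)$. By the energy inequality, the same bound holds for the $\HH$ norm of $v-w$ on each slice of $K$.

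Apply Lemma \ref{llin} to a multiple of $w$. This yields an affine function $A$, with coefficients $O(\eps)$, such that $N_3(w-|t|^{-b}A;0,\theta,t)\le C\theta^{\alpha'}\eps$ for $\theta/2\le-t\le2\theta$. Set $L':=L-A/(a\kappa)$. The derivative of $L\mapsto\Phi_L$ at $L=0$, in the direction $A$, is $-a\kappa|t|^{-b}A$. Therefore
\[
\Phi_{L'}-\Phi_L=|t|^{-b}A+O_\theta(\eps_1\eps)\quad\text{in }C^1\big(B_{3\theta}\times[-2\theta,-\theta/2]\big).
\]
For small $\eps_1$, the time $L'(0)-\theta$ lies in $[-2\theta,-\theta/2]$. Adding the three errors, we find
\[
E_3(0,\theta,L')\le\big(C\theta^{\alpha'}+C_\theta\,\eps_1^{q-1}\big)\eps.
\]
Choose $\theta$ so that $C\theta^{\alpha'}\le\theta^\alpha/2$, and then $\eps_1$ so that $C_\theta\eps_1^{q-1}\le\theta^\alpha/2$.
\end{proof}

\begin{lemma}\label{lit}
There is $\eps_2>0$ with the following property. Suppose that $|\nabla L_0|\le\eps_1/2$ and $E_2(y,r,L_0)\le\eps\le\eps_2$, and let $r_k:=\theta^kr$. Then there are affine functions $L_k$ and $L^y$ such that $L^y(y)=T(y)$, $E_3(y,r_k,L_k)\le\theta^{k\alpha}\eps$ for $k\ge1$, and
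\begin{equation}\label{conv}
r_k^{-1}|L_k(y)-L^y(y)|+|\nabla L_k-\nabla L^y|\le C\theta^{k\alpha}\eps,\qquad k\ge0.
\end{equation}
\end{lemma}

\begin{proof}
We iterate Lemma \ref{limp}. The slopes change by at most $C\eps$ in total, so they remain below $\eps_1$ if $\eps_2$ is small. Summing geometric series gives a limit $L^y$ that satisfies \eqref{conv}.

The points $(y,L_k(y)-r_k)$ lie in $\D$, so $T(y)\ge L^y(y)$. If the inequality were strict, then $u_t$ would be bounded in $L^2$ on time slices near $(y,L^y(y))$. Since $b>n/2$, the quantity
\[
r_k^{b-n/2}\,\|u_t(\cdot,L_k(y)-r_k)\|_{L^2(B(y,r_k))}
\]
would tend to zero. But the corresponding quantity for $\Phi_{L_k}$ is bounded below, and the excess tends to zero. Hence $T(y)=L^y(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pflat}]
After a translation, a Lorentz transformation, and possibly a change of sign, we may suppose that the given point of $\Ss$ is the origin, and that $u_r\to\Phi_0$ in $H^1_\loc(\{t<0\})$. By Fubini's theorem and rescaling, we may then assume that $E_3(0,1,0)\le\eps$, with $\eps$ as small as we please. For every $|y|\le1$ we have $E_2(y,1,0)\le\eps$. So Lemma \ref{lit} applies at $y$, with $r=1$ and $L_0=0$.

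Let $k\ge1$ and $|y'-y|\le r_k/2$, and put $r':=r_k+\nabla L_k\cdot(y'-y)$. Then $L_k(y')-r'=L_k(y)-r_k$ and $|r'/r_k-1|\le1/10$, so $B(y',2r')\subset B(y,3r_k)$. Hence
\[
E_2(y',r',L_k)\le C\theta^{k\alpha}\eps.
\]
We apply Lemma \ref{lit} at $y'$, starting from $L_k$, and obtain $|T(y')-L_k(y')|\le C\eps\,r_k^{1+\alpha}$. Together with \eqref{conv}, this gives
\[
|T(y')-L^y(y')|\le C\eps\,|y'-y|^{1+\alpha},\qquad|y|\le1,\quad|y'-y|\le\theta/2.
\]
Therefore $T\in C^{1,\alpha}(B_1)$, with $\nabla T(y)=\nabla L^y$ and $|\nabla T|\le C\eps$.

It remains to see that each point of $B_1$ is an ODE point. Given a small $s>0$, choose $k$ with $0.6\,\theta r_k\le s\le0.9\,r_k$. For small $\eps$, the cylinder
\[
Z(y,s):=B(y,s)\times\big(T(y)-s,\,T(y)-s/2\big)
\]
lies in the region covered by \eqref{inter} at the $k$-th step. By \eqref{inter} and \eqref{conv},
\[
N_1(u-\Phi_{L^y};y,s,t)\le Cs^\alpha,\qquad T(y)-s<t<T(y)-s/2.
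\]
Now fix $y_0\in B_1$ and a compact set $K\subset\{t<\nabla T(y_0)\cdot x\}$. For small $r$, the set $(y_0,T(y_0))+rK$ is covered by boundedly many cylinders $Z(y,s)$ with $|y-y_0|\lesssim r$ and $s\approx r$, with constants depending on $K$. On each of them, $L^y-L^{y_0}=O(r^{1+\alpha})$ and $\nabla L^y-\nabla L^{y_0}=O(r^\alpha)$. Thus the rescalings of $u$ at $y_0$ converge to $\Phi_{\nabla T(y_0)}$ in $H^1_\loc$.

Finally, a spacelike $C^{1,\alpha}$ graph remains one when we return to the original frame.
\end{proof}

\section{Proof of Corollary \ref{c1}}\label{s6}

If $T$ is differentiable at a non-characteristic point, then $|\nabla T|<1$ there. By Theorem \ref{t1}, almost every non-characteristic point $x_0$ is therefore an ODE point. We may assume that $u_r\to\Phi_d$.

Choose $\sigma>0$ with $|d|(1+2\sigma)<1-\sigma$. By Fubini's theorem, there are times $s_r\in[-1-\sigma,-1]$ such that
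\[
\|(u_r-\Phi_d)[s_r]\|_{\HH(B_{1+2\sigma})}\to0.
\]
Apply Lemma \ref{lstab} to the cones over $B_{1+2\sigma}\times\{s_r\}$, truncated at $t=-1+\sigma$. It gives $u_r[-1]\to\Phi_d[-1]$ in $\HH(B_1)$. With $r=e^{-s}$, we have
\[
w(y,s)=u_r(y,-1),\qquad\partial_sw=-\big(au_r+y\cdot\nabla u_r-\partial_tu_r\big)(y,-1).
\]
Since $\Phi_d$ is homogeneous of degree $-a$, the second expression tends to zero in $L^2(B_1)$.\qed

\end{document}
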